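\documentclass{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\Jacbar}{\overline{J}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}

\title{Multiplicities, multisections, and non-primitive rational curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,L)$ be a general primitively polarised K3 surface of genus $g$. Chen conjectured that every rational curve in $|mL|$ is nodal, and proved this for $m=1$. We show that for every fixed $m$ the conjecture holds for a proportion of the curves tending to $1$ as $g\to\infty$, and that the number of nodal rational curves is asymptotic to the Yau--Zaslow number. We also show that on any K3 surface, in any class, the Yau--Zaslow number bounds the number of rational curves counted with multiplicity.
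\end{abstract}

\section{Introduction}
Let $X$ be a complex projective K3 surface and $\beta$ an effective class. A rational curve will always mean an integral curve of geometric genus $0$. We compare the number of rational curves in $|\beta|$ with the Yau--Zaslow number \cite{YZ}
\[
N(\beta)=p_{24}(\beta^2/2+1),\qquad\text{where}\quad \sum_{n}p_k(n)q^n=\prod_{i\geq1}(1-q^i)^{-k}.
\]

A rational curve $C\subset X$ carries a multiplicity, the Euler characteristic $\chi(\Jacbar_C)$ of its compactified Jacobian. Repairing an argument of Fantechi--G\"ottsche--van Straten \cite{FGS}, Zhao \cite[Corollary 1]{Zhao} proves that
\begin{equation}\label{eq:length}
\chi(\Jacbar_C)=\operatorname{length}\bigl(M_0(X,[C])_{[f_C]}\bigr),
\end{equation}
the length of the moduli space of stable maps at the normalisation $f_C$. So the multiplicity is positive, and it is $1$ if $C$ is nodal.

When all members of $|\beta|$ are integral, the multiplicities add up to $N(\beta)$ by Beauville \cite{Beau}. When $(X,L)$ is a general primitively polarised K3 surface, all rational curves in $|L|$ are nodal by Chen \cite{Chen2}, so there are exactly $N(L)$ of them. Chen \cite{Chen1} conjectured that all rational curves in $|mL|$ are nodal as well, for every $m$.

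For non-primitive classes, Klemm--Maulik--Pandharipande--Scheidegger \cite{KMPS} prove the Yau--Zaslow formula as an identity of Gromov--Witten invariants. Reducible and non-reduced curves make virtual contributions to it, so it does not by itself bound the number of rational curves in either direction. Our first result is that it is an upper bound.

\begin{theorem}[Theorem \ref{thm:upper}]\label{A}
For every complex projective K3 surface $X$ and every effective class $\beta$,
\[
\sum_{C\in|\beta|\text{ rational}}\chi(\Jacbar_C)\leq N(\beta).
\]
\end{theorem}

Our main result is that nodal curves alone attain this bound asymptotically.

\begin{theorem}[Theorem \ref{thm:main}]\label{B}
Fix $m\geq2$. The number of nodal rational curves in $|mL|$ on a general primitively polarised K3 surface $(X,L)$ of genus $g$ is
\[
(1+o(1))\,N(mL)\sim\frac{e^{4\pi m\sqrt g}}{\sqrt2\,(m^2g)^{27/4}}\qquad\text{as }g\to\infty.
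\]
\end{theorem}

Together, the two theorems give Chen's conjecture with density one.

\begin{coro}\label{C}
Fix $m$. Among the rational curves in $|mL|$ on a general K3 surface of genus $g$, the proportion that are nodal tends to $1$ as $g\to\infty$. This holds whether or not the curves are weighted by $\chi(\Jacbar_C)$.
\end{coro}

We do not prove the full conjecture. Our argument leaves room for $o(N(mL))$ exceptional curves, and it says nothing about $m\to\infty$ with $g$ fixed.

\subsection*{Non-primitive classes}
Chen \cite{Chen1} shows that $|mL|$ contains a nodal rational curve on the general K3 surface. Chen--Gounelas--Liedtke \cite{CGL} find rational curves of unbounded degree on every complex projective K3 surface. Enumerative results have concentrated on $m=2$; see \cite{LL,Wu} and the survey \cite{Ded}. For $g=m=2$, Gathmann \cite{Gath} finds $70956$ rational curves, while $N(2L)=176256$. Thus the inequality of Theorem \ref{A} can be strict.

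\subsection*{Idea of the proof}
For Theorem \ref{A} we place $X$ in a threefold and reglue a neighbourhood of its rational curves holomorphically, until all of them are smooth, disjoint and rigid. The regluing follows Pardon \cite{Par}; see also \cite{BKL}. Because the complex structure stays integrable, every curve counts positively.

For Theorem \ref{B} we specialise to an elliptic K3 surface, as Bryan--Leung \cite{BL} and Chen \cite{Chen2} do for $m=1$. Their section is replaced by rational multisections of degree $m$. These are Noether--Lefschetz points on a Hurwitz space, and we count them by a volume, in the manner of Tayou--Tholozan \cite{TT}. The volume is the Aspinwall--Morrison number $m^{-3}$, and the covolume of the lattice contributes $m^{-10}$. The product $m^{-13}$ is exactly the constant that the Yau--Zaslow formula requires.

To each multisection we attach singular fibres, indexed by partitions as in \cite{BL}, and smooth the result by flops. A singularity worse than a node forces a linear relation among the sizes of the partitions, and such relations are rare.

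Section \ref{sec:pre} collects background. We prove Theorem \ref{A} in Section \ref{sec:upper}, count multisections in Section \ref{sec:multi}, and prove Theorem \ref{B} in Section \ref{sec:fibres}.

\section{Partitions and $(-2)$-curves}\label{sec:pre}
\subsection{Partitions}
We use the classical estimate \cite[Theorem 6.2]{And}
\begin{equation}\label{eq:HR}
p_k(n)\sim\frac1{\sqrt2}\Bigl(\frac k{24}\Bigr)^{(k+1)/4}n^{-(k+3)/4}e^{\pi\sqrt{2kn/3}}\qquad(n\to\infty).
\end{equation}
For a partition $\lambda$, let $k_j(\lambda)$ be the number of boxes of content $j$. Let $I(\lambda)=\{\lambda_a-a+\frac12:a\geq1\}$ be its Maya diagram, so that
\begin{equation}\label{eq:maya}
\mathbf 1_{I(\lambda)}(j+\tfrac12)=\mathbf 1_{I(\emptyset)}(j+\tfrac12)+k_j(\lambda)-k_{j+1}(\lambda).
\end{equation}
The set $I(\lambda)$ is obtained from $I(\emptyset)$ by replacing at most $\sqrt{|\lambda|}$ elements, and this raises the sum of the elements by $|\lambda|$.

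Fix a finite set $B$ with $b\geq2$ elements. Let $\Pi(k)$ be the set of tuples $(\lambda_x)_{x\in B}$ of partitions of total size $k$; it has $p_b(k)$ elements. Call a tuple \emph{balanced} if $|\lambda_x|\geq k/2b$ for all $x$.

\begin{lemma}\label{lem:random}
\begin{enumerate}
\item The proportion of balanced tuples in $\Pi(k)$ tends to $1$ as $k\to\infty$.
\item Fix $x_1\neq x_2$, and fix $\lambda_x$ for all other $x$. Among the resulting elements of $\Pi(k)$, the proportion that are balanced and have a prescribed value of $|\lambda_{x_1}|$ is $O(k^{-3/4})$, uniformly in all choices.
\end{enumerate}
\end{lemma}
\begin{proof}
For $l\leq k/2b$, the quantity $\sqrt l+\sqrt{(b-1)(k-l)}$ is smaller than $\sqrt{bk}$ by at least a fixed multiple of $\sqrt k$. By (\ref{eq:HR}), $p_1(l)p_{b-1}(k-l)/p_b(k)$ is then exponentially small in $\sqrt k$. This gives (1).

In (2) the proportion is $0$ or $p_1(l_1)p_1(l_2)/p_2(l_1+l_2)$ with $k/2b\leq l_1,l_2\leq k$. As $\sqrt{l_1}+\sqrt{l_2}\leq\sqrt{2(l_1+l_2)}$, this is $O(k^{-2}/k^{-5/4})$ by (\ref{eq:HR}).
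\end{proof}

\subsection{Chains of $(-2)$-curves}
Let $\cW\to\Delta$ be a smooth family of complex surfaces $W_t$ over a disc, with a relative holomorphic symplectic form $\omega_t$. Let $(R_j)$ be a chain of $(-2)$-curves in $W_0$, indexed by an interval of integers. We shrink $\Delta$ freely. The following facts are standard \cite{KM,BR}.

Near the chain, $\cW$ is a simultaneous resolution of
\begin{equation}\label{eq:A}
\xi\eta=\prod_i\bigl(z-\tau_i(t)\bigr),\qquad\tau_i(0)=0,
\end{equation}
where $i$ runs through the half-integers $j\pm\frac12$. On $W_0$, the function $z$ vanishes to order $1$ along each $R_j$, and $\xi$ vanishes to order $\#\{i<j\}$.

Suppose the $\tau_i(t)$ are distinct for $t\neq0$. Each reordering of them gives another simultaneous resolution. It has the same fibres for $t\neq0$, and its central fibre is again $W_0$. The identification of homology between the fibres changes by the corresponding element of the Weyl group, which is generated by the reflections $\alpha\mapsto\alpha+(\alpha\cdot R_j)R_j$.

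We have $\omega_t=h\,\frac{d\xi}\xi\wedge dz$ with $h$ a unit. Integrating over the vanishing sphere above the segment between two consecutive roots gives
\begin{equation}\label{eq:period}
\int_{R_j}\omega_t=2\pi\sqrt{-1}\,\bigl(\tau_{j+1/2}(t)-\tau_{j-1/2}(t)\bigr)\bigl(\pm h(0)+o(1)\bigr),
\end{equation}
with a sign independent of $j$. For a chain of length one we obtain:

\begin{lemma}\label{lem:deform}
A $(-2)$-curve $R\subset W_0$ with $\int_R\omega_t\equiv0$ extends to a smooth family of rational curves over $\Delta$.
\end{lemma}
\begin{proof}
By (\ref{eq:period}) the two roots coincide, so the family is a product near $R$.
\end{proof}

\section{The upper bound}\label{sec:upper}
\subsection{Regluing a threefold}
Fix an ample class $H$ on $X$ and put $d=H\cdot\beta$. We may assume that $|\beta|$ contains a rational curve. Then every class $\gamma$ dividing $\beta$ is effective.

Choose a family $\cX\to\Delta$ with central fibre $X$, whose Kodaira--Spencer class pairs non-trivially with each of the finitely many effective classes of degree at most $d$. After shrinking $\Delta$, the threefold $\cX$ is tamed by a symplectic form of class $H$, and all its compact curves of degree at most $d$ lie in $X$. Its genus $0$ Gromov--Witten invariants are the reduced invariants of $X$ \cite{MP,KT}. So \cite[Theorem 1]{KMPS} gives
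\begin{equation}\label{eq:KMPS}
\mathrm{GW}(\gamma)=\sum_{k|\gamma}k^{-3}N(\gamma/k)\qquad\text{for all }\gamma\text{ dividing }\beta.
\end{equation}

Let $Z$ be the union of the finitely many rational curves in $X$ of degree at most $d$. For each component of $Z$ choose a chart $(z,w)\in\CC\times\CC^2$ on $\cX$, defined for $|z|,|w|<4$, in which $Z$ is $\{w=0\}$ and lies on that component. Take the charts disjoint. Let $U$ be the complement in $\cX$ of the sets $\{|z|\leq2,\ |w|=1\}$. We call $\{|z|<2,\ |w|<1\}$ a \emph{box}.

Let $V$ be the direct sum of one copy of $\CC[z^{\pm1},w_1,w_2]^2$ for each box, with the supremum norm on $\{\frac12\leq|z|\leq3,\ |w|\leq3\}$. Fix a smooth function $\chi$ on $[1,2]$, equal to $1$ near $1$ and to $0$ near $2$. For small $v\in V$, change the complex structure on each region $\{1<|z|<2,\ |w|<1\}$ to the pullback of the standard one under
\[
(z,w)\longmapsto\bigl(z,\ w+\chi(|z|)\,v(z,w)\bigr).
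\]
This map is holomorphic near $|z|=1$ and $|z|=2$, so we get a complex manifold $U_v$. Over finite-dimensional subspaces of $V$ the $U_v$ form holomorphic families. The function $z$ remains holomorphic on each box.

Fix a compact neighbourhood $K\subset U$ of $Z$. In this section, stable maps and rational curves in $U_v$ are understood to lie in $K$ and to have genus $0$ and degree at most $d$. By Gromov compactness there is $\varepsilon_0>0$ such that the following hold for $\|v\|<\varepsilon_0$.
\begin{enumerate}
\item[(a)] All stable maps lie in the interior of $K$. Their moduli space is therefore proper over any finite-dimensional ball of parameters.
\item[(b)] Every rational curve meets a box. There it is a proper branched cover of the disc $|z|<2$.
\item[(c)] For the rational curves $C\in|\beta|$, the stable maps near the points $[f_C]$ form disjoint open and closed parts of the relative moduli space. These consist of birational maps from $\PP^1$.
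\end{enumerate}

\begin{lemma}\label{lem:KS}
Let $\Sigma$ be a disjoint union of copies of $\PP^1$, let $f:\Sigma\to U_v$ be generically injective with rational curves as images, and let $D$ be an effective divisor on $\Sigma$. The Kodaira--Spencer map $V\to H^1(\Sigma,N_f(-D))$ is surjective, where $N_f=f^*T_{U_v}/T_\Sigma$.
\end{lemma}
\begin{proof}
By Serre duality, a functional on the target is a section $\sigma$ of $f^*\Omega_{U_v}\otimes K_\Sigma(D)$ that kills $T_\Sigma$. Suppose it vanishes on the image of $V$.

In each box choose a generic circle $|z|=\rho$ near which $\chi=1$, and put $w'=w+v(z,w)$. The direction $v'\in V$ is represented by the cocycle $v'\cdot\partial_{w'}$ along these circles. Hence
\[
\int_{f^{-1}\{|z|=\rho\}}z^aP(w)\,\sigma(\partial_{w'_l})=0
\]
for $l=1,2$, all $a\in\mathbb Z$ and all polynomials $P$. Varying $a$ shows that the sum of $P(w)\sigma(\partial_{w'_l})$ over the sheets of $\Sigma$ above the circle vanishes. Distinct sheets have distinct values of $w$ at a generic $z$. Varying $P$ therefore shows that $\sigma(\partial_{w'_l})=0$ on each sheet.

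On a sheet, $T_\Sigma$ and the $\partial_{w'_l}$ span the tangent space. By (b), $\sigma$ vanishes on every component of $\Sigma$.
\end{proof}

\begin{lemma}\label{lem:generic}
There is $v$ with $\|v\|<\varepsilon_0$ such that the rational curves in $U_v$ are smooth and pairwise disjoint, with normal bundle $\OO(-1)^{\oplus2}$.
\end{lemma}
\begin{proof}
We arrange this for curves of degree at most $e$, by induction on $e$. Suppose it holds at $v$ in degrees below $e$.

A smooth curve with normal bundle $N=\OO(-1)^{\oplus2}$ deforms uniquely with $v$, and $H^0(f^*N)=0$ for every stable map $f$ onto it. So the covers of such a curve form an open and closed part of the relative moduli space. It follows from (a) that the induction hypothesis persists under small changes of $v$. It also follows that the remaining stable maps of degree $e$ form a proper family. They are birational maps from $\PP^1$, because the curves of lower degree are disjoint.

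By Lemma \ref{lem:KS} and compactness, some finite-dimensional $V'\subset V$ surjects onto $H^1(N_f)$ for all these maps. Their moduli space is then smooth over $\CC$ when the parameter ranges over a neighbourhood of $v$ in $v+V'$. By Sard's theorem we can perturb $v$ so that $H^1(N_f)=0$ for all of them. As $c_1(U)=0$, we have $\chi(N_f)=0$, so also $H^0(N_f)=0$. Thus there are finitely many such maps, and they are immersions with $N_f=\OO(-1)^{\oplus2}$.

There remain finitely many pairs $p\neq q$, on the normalisations of the curves of degree at most $e$, with $f(p)=f(q)$. Enlarge $V'$ so that it surjects onto
\[
H^1(N_f(-p-q))=N_f|_p\oplus N_f|_q
\]
for each pair. Then $(v',p',q')\mapsto f_{v'}(p')-f_{v'}(q')\in\CC^3$ is a submersion near $(v,p,q)$. Its zero set has dimension $\dim V'-1$, so a generic small perturbation removes all these pairs.
\end{proof}

\subsection{Counting the curves}
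\begin{thm}[Theorem \ref{A}]\label{thm:upper}
We have $\sum_{C\in|\beta|\text{ rational}}\chi(\Jacbar_C)\leq N(\beta)$.
\end{thm}
\begin{proof}
Take $v$ as in Lemma \ref{lem:generic}, and let $n(\gamma)$ be the number of rational curves of class $\gamma$ in $U_v$. The virtual degree of a proper, open and closed part of the relative moduli space is constant along the family $U_{sv}$, $|s|\leq1$ (see \cite{BF}, and \cite{Par} for the analytic setting). The $k$-fold covers of each curve in $U_v$ contribute $k^{-3}$, by the Aspinwall--Morrison formula \cite{AM,Voi}. Hence $\mathrm{GW}(\gamma)=\sum_{k|\gamma}k^{-3}n(\gamma/k)$, and (\ref{eq:KMPS}) gives $n(\beta)=N(\beta)$.

Each $[f_C]$ is an isolated point of the moduli space of $\cX$, which has virtual dimension $0$. So its virtual degree is its length. This is at least its length in the moduli space of $X$, which is $\chi(\Jacbar_C)$ by (\ref{eq:length}). By (c), it therefore deforms to at least $\chi(\Jacbar_C)$ curves of class $\beta$ in $U_v$, and different $C$ give different curves.
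\end{proof}

\section{Rational multisections}\label{sec:multi}
Fix $m\geq2$ and put $r=2m-2$. Fix an elliptic K3 surface $\pi:X_0\to\PP^1$ with a section $O$, fibre class $F$, and $24$ nodal fibres. Let $\mathfrak D\subset\PP^1$ be its discriminant.

\begin{defi}
A \emph{good multisection of height $j$} is an immersion $f:\PP^1\to X_0$, birational onto a curve of class $mO+jF$, such that $\phi=\pi f$ is unramified over $\mathfrak D$. Let $a(j)$ be the number of these, up to reparametrisation.
\end{defi}

\begin{prop}\label{prop:count}
For every $\theta<1$ there is a constant $K$ such that
\[
\liminf_{\epsilon\to0^+}\ \epsilon^{12(m-1)}\sum_{0<j\leq K/\epsilon}a(j)\,e^{-2\pi\epsilon j}\geq\theta\,m^{-13}.
\]
\end{prop}

\subsection{Multisections as Hodge classes}
Let $\mathcal H\subset\overline M_0(\PP^1,m)$ be the open substack of simply branched covers $\phi:\PP^1\to\PP^1$ that are unramified over $\mathfrak D$. It is smooth of dimension $r$. For $\phi\in\mathcal H$, the pullback $Y_\phi$ of $X_0$ is a smooth, simply connected elliptic surface with $24m$ nodal fibres. It has $b_2=24m-2$ and $p_g=2m-1$. Denote its zero section and fibre by $O'$ and $F'$.

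Let $\Lambda_\phi\subset H^2(Y_\phi,\mathbb Z)$ be the orthogonal complement of $O'$, $F'$ and $\phi^*H^2(X_0,\mathbb Z)$. The lattice $\langle O',F'\rangle^\perp$ is unimodular. It contains the pullback of the unimodular rank $20$ lattice $\langle O,F\rangle^\perp$, with the form multiplied by $m$. Hence
\begin{equation}\label{eq:disc}
|\operatorname{disc}\Lambda_\phi|\leq m^{20}.
\end{equation}
The $\Lambda_\phi$ form a polarised variation of Hodge structure with Hodge numbers $(r,10r,r)$.

Choose a smooth projective variety $M$ with a generically finite map onto $\overline M_0(\PP^1,m)$, of degree $D$. By adding a level structure and resolving, we may assume the following. There is an open set $M^\circ\subset M$, finite \'etale over an open substack of $\mathcal H$, whose complement is a simple normal crossing divisor, and the local monodromies of $H^2(Y_\phi)$ around this divisor are unipotent.

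Over $M^\circ$, split the flat bundle $\Lambda\otimes\mathbb R$ orthogonally as $V^+\oplus V^-$. Here $V^+$ is the real part of $\Lambda^{2,0}\oplus\Lambda^{0,2}$, and $V^-$ is the real part of $\Lambda^{1,1}$. The form is positive definite on $V^+$ and negative definite on $V^-$; write $|v|^2=-v^2$ on $V^-$.

The total space of $V^-$ has real dimension $12r=\operatorname{rank}\Lambda$. Parallel transport gives locally defined maps $b$ from it to a fixed fibre of $\Lambda\otimes\mathbb R$. Call a point of $V^-$ \emph{regular} if $b$ is a local diffeomorphism there. Equivalently, at that point the flat extension of the vector leaves $V^-$ to first order in every direction of $M^\circ$. The regular points form an open set. It is stable under positive scaling and misses the zero section.

\begin{lemma}\label{lem:good}
Each regular point $(y,\gamma)\in V^-$ with $\gamma\in\Lambda_y$ determines a good multisection of height $|\gamma|^2/2$. Each good multisection arises from at most $D$ such points.
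\end{lemma}
\begin{proof}
Let $\phi$ be the cover given by $y$, and put $j=|\gamma|^2/2$. The class $\gamma$ is algebraic and all fibres of $Y_\phi$ are irreducible. So $O'+\gamma+jF'$ is the class of a section $P$ \cite{Shi}. It maps to a curve $f:\PP^1\to X_0$ of class $mO+jF$.

The cover $\phi$ has monodromy group $S_m$, so it has no intermediate covers. If $f$ were not birational, $P$ would therefore be pulled back from $X_0$, forcing $\gamma=0$.

If $f$ were not an immersion, $N_f$ would have torsion, and $f$ would have a non-trivial first order deformation. This induces a deformation of $\phi$ along which $P$ extends, so that $\gamma$ remains of type $(1,1)$ to first order. By regularity the deformation of $\phi$ is trivial. We are left with a first order deformation of $P$ in $Y_\phi$, which is trivial because $P^2<0$. This is a contradiction.

Finally, $f$ determines $(y,\gamma)$ once we choose a point in the fibre of $M^\circ\to\mathcal H$ over $\pi f$.
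\end{proof}

\subsection{The volume}
Let $\mathrm{vol}$ be the translation invariant volume form on $\Lambda\otimes\mathbb R$ defined by the intersection form. Then $\mu=|b^*\mathrm{vol}|$ is a well-defined measure on $V^-$, and it gives no mass to the non-regular points.

\begin{lemma}\label{lem:gauss}
Let $c_r(\Lambda^{2,0})$ be the top Chern form of the Hodge metric. Then
\[
\int_{V^-}e^{-\pi|v|^2}d\mu\geq\Bigl|\int_{M^\circ}c_r(\Lambda^{2,0})\Bigr|.
\]
\end{lemma}
\begin{proof}
Choose local orthonormal frames $e_a$ of $V^+$ and $n_k$ of $V^-$. Let $\beta_{ak}$ be the $e_a$-component of $\nabla n_k$; it is also the $n_k$-component of $\nabla e_a$. Since $\nabla$ is flat, the projected connection on $V^+$ has curvature $\Omega_{ab}=-\sum_k\beta_{ak}\wedge\beta_{bk}$. In the fibre coordinates $v=\sum v_kn_k$,
\[
b^*\mathrm{vol}=\pm\bigwedge_{a=1}^{2r}\Bigl(\sum_kv_k\beta_{ak}\Bigr)\wedge dv_1\wedge\dots\wedge dv_{10r}.
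\]
The Gaussian $e^{-\pi|v|^2}dv$ has mass $1$ and covariance $1/2\pi$. By Wick's formula, the fibre integral of $e^{-\pi|v|^2}b^*\mathrm{vol}$ is $\pm\operatorname{Pf}(\Omega/2\pi)$. The projection $V^+\to\Lambda^{2,0}$ identifies the projected connection with the Chern connection, so this Pfaffian is $\pm c_r(\Lambda^{2,0})$. Taking absolute values inside the integral proves the lemma.
\end{proof}

\begin{lemma}\label{lem:AM}
We have $\int_{M^\circ}c_r(\Lambda^{2,0})=D\,m^{-3}$.
\end{lemma}
\begin{proof}
By Cattani--Kaplan--Schmid \cite[(5.23)]{CKS}, the Chern forms of the Hodge metric are integrable and represent the Chern classes of the canonical extension to $M$. The bundle $H^{2,0}(Y_\phi)$ is the sum of $\Lambda^{2,0}$ and the constant line $H^{2,0}(X_0)$. So it suffices to identify the canonical extension $E$ of $H^{2,0}(Y_\phi)$.

Let $q:\mathcal C\to M$ and $\phi:\mathcal C\to\PP^1$ be the universal stable map. The singularities of $\mathcal C$ have the form $xy=\text{monomial}$, so they are rational and Gorenstein. Choose a resolution $\mathcal C'\to\mathcal C$, an isomorphism over $M^\circ$, on which $\phi^{-1}(\mathfrak D)$ has normal crossing support. The singularities of $\mathcal C'\times_{\PP^1}X_0$ then have the same form. Let $p:\mathcal Y\to M$ be a resolution of this fibre product that is an isomorphism over $M^\circ$.

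By the theorem of Kawamata and Koll\'ar \cite[Theorem 2.6]{Kol}, $E=p_*\omega_{\mathcal Y/M}$. Since $\omega_{X_0/\PP^1}=\pi^*\OO(2)$ and all the singularities are rational and Gorenstein,
\[
E=q_*\bigl(\omega_{\mathcal C/M}\otimes\phi^*\OO(2)\bigr)=\bigl(R^1q_*\phi^*\OO(-2)\bigr)^\vee.
\]
The Euler sequence on $\PP^1$ gives
\[
0\to\OO_M\to R^1q_*\phi^*\OO(-2)\to R^1q_*\phi^*\OO(-1)^{\oplus2}\to0.
\]
As $r$ is even, $c_r(E)$ is the top Chern class of the last bundle. Its degree on $\overline M_0(\PP^1,m)$ is $m^{-3}$ by the Aspinwall--Morrison formula \cite{AM,Voi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
By Lemmas \ref{lem:gauss} and \ref{lem:AM}, there is a continuous function $\psi$ with compact support in the regular set, such that
\[
0\leq\psi\leq e^{-\pi|v|^2}\qquad\text{and}\qquad\int\psi\,d\mu\geq\theta Dm^{-3}.
\]
Choose $K$ with $|v|^2\leq2K$ on its support. Use a partition of unity subordinate to open sets on which $b$ is a diffeomorphism. Convergence of Riemann sums then gives
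\[
\lim_{\epsilon\to0^+}\epsilon^{6r}\sum_{(y,\gamma)}\psi(y,\sqrt\epsilon\,\gamma)=|\operatorname{disc}\Lambda|^{-1/2}\int\psi\,d\mu,
\]
where the sum runs over the points of $V^-$ with $\gamma\in\Lambda_y$. By (\ref{eq:disc}), the limit is at least $\theta Dm^{-13}$. By Lemma \ref{lem:good}, the sum is at most $D\sum_{0<j\leq K/\epsilon}a(j)e^{-2\pi\epsilon j}$. Finally, $6r=12(m-1)$.
\end{proof}

\section{Attaching singular fibres}\label{sec:fibres}
Let $g\geq3$ and $n=mg$. The class $L=O+gF$ is a primitive polarisation of genus $g$ on $X_0$, and $mL=mO+nF$. By the local Torelli theorem there is a deformation $\cX\to\Delta$ of $(X_0,L)$ with a relative symplectic form satisfying
\begin{equation}\label{eq:periods}
\int_L\omega_t=0,\qquad\int_F\omega_t=t.
\end{equation}
Let $f$ be a good multisection of height $0<j\leq n$. The set $B=\phi^{-1}(\mathfrak D)$ has $24m$ points; write $B_u=\phi^{-1}(u)$. A \emph{label} is a tuple $\lambda=(\lambda_x)_{x\in B}\in\Pi(n-j)$.

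\subsection{Construction of the curves}
The universal cover of a nodal fibre is an infinite chain of rational curves $R_l$, $l\in\mathbb Z$. Let $\Gamma_0=\PP^1$ be the source of $f$. At each $x\in B$, attach a copy $(R_{x,l})_{|l|\leq n}$ of part of this chain, joining $x$ to the point of $R_{x,0}$ above $f(x)$. We obtain a nodal curve $\Gamma$ and a map $\iota:\Gamma\to X_0$ which is locally an embedding.

Such a map extends to a local biholomorphism $\cW\to\cX$ from a manifold containing $\Gamma$. Indeed, take the pairs $(p,y)\in\Gamma\times\cX$ with $y$ very close to $\iota(p)$, and identify $(p,y)$ with $(p',y)$ when $p$ is close to $p'$. We get a smooth family $\cW\to\Delta$ of symplectic surfaces. Every component of $\Gamma$ is an immersed rational curve in a K3 surface, so it is a $(-2)$-curve in $W_0$.

\begin{prop}\label{prop:construct}
For each label $\lambda$ and small $t\neq0$, the surface $W_t$ contains a smooth rational curve $\widetilde C^\lambda_t$ of class
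\[
\alpha_\lambda=\Gamma_0+\sum_{x,l}k_l(\lambda_x)R_{x,l}.
\]
It maps immersively and birationally onto a rational curve $C^\lambda_t\in|mL|$ on $X_t$. Given finitely many pairs $(f,\lambda)$, these curves are distinct for small $t\neq0$.
\end{prop}
\begin{proof}
By (\ref{eq:maya}), $\alpha_\lambda\cdot R_{x,l}=1$ if a box of content $l$ can be added to $\lambda_x$. Reflection in $R_{x,l}$ then adds that box. So $\alpha_\lambda$ lies in the orbit of $\Gamma_0$ under the Weyl groups of the chains.

Every $R_{x,l}$ has period $t$, so by (\ref{eq:period}) the roots in (\ref{eq:A}) are distinct for $t\neq0$. Reordering the roots of each chain gives a family $\cW'$, with the same fibres for $t\neq0$, in which the curve $\Gamma_0\subset W'_0$ has class $\alpha_\lambda$. This class maps to $mL$, so its period vanishes. By Lemma \ref{lem:deform}, $\Gamma_0$ deforms in $\cW'$. This gives $\widetilde C^\lambda_t$, and its map to $X_t$ is an immersion.

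In $\cW$ the curves $\widetilde C^\lambda_t$ converge to the cycle $\alpha_\lambda$. Their images therefore converge to $f(\Gamma_0)$, with multiplicity one, plus fibres. So the map to $X_t$ is birational, and the limit determines $f$.

Suppose two labels for the same $f$ give the same curve in $X_t$. Its normalisation then has two lifts to $W_t$. They agree on the unique sheet near a general point of $f(\Gamma_0)$, hence everywhere. So the two classes $\alpha_\lambda$ agree, and so do the labels.
\end{proof}

\subsection{Local equations}
Fix $u\in\mathfrak D$. Apply the neighbourhood construction to the longer chain $(R_l)_{|l|\leq3n+2}$ over $\pi^{-1}(u)$, and take coordinates (\ref{eq:A}) there. By (\ref{eq:period}) and (\ref{eq:periods}), after translating and scaling $z$ we have
\[
\tau_i(t)=it+O(t^2).
\]
Here and below $i$ is a half-integer. For a set $I$ of indices, put $P_I=\prod_{i\in I}(z-\tau_i(t))$.

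Let $x\in B_u$ and $|k|\leq2n+1$. Shifting by $k$ embeds the chain at $x$ in the long chain. It carries the part of $\widetilde C^\lambda_t$ near that chain to a family of discs $D_{x,k}$. In $\cW'$ this family is smooth, and its central member is transverse to the exceptional curve at $x$. So $(z,t)$ are coordinates on it. Factorising (\ref{eq:A}) on it gives
\begin{equation}\label{eq:disc-eq}
\xi=c\,P_I,\qquad\eta=c^{-1}P_{I^c},
\end{equation}
for a unit $c(z,t)$ and a set $I$. The function $c(z,0)$ depends on $f$, $x$ and $k$, but not on $\lambda$.

The intersection number of the disc (\ref{eq:disc-eq}) with the class $R_l$ is $\mathbf 1_I(l-\frac12)-\mathbf 1_I(l+\frac12)$. Comparing with $\alpha_\lambda$ and using (\ref{eq:maya}), we see that $I$ is the part of $I(\lambda_x)+k$ in our range of indices. In particular $|I|-k$ is a constant.

Next we describe how the curve moves to first order in $t$. For $p\in\Gamma_0\setminus B$, write the branch through $p$ as a graph $w=h_p(z,t)$, in local coordinates $(z,w,t)$ on $\cX$ centred at $f(p)$. Put $a_p=\partial_th_p(0,0)$. For $x\in B$, put $a_x=\partial_t\log c(0,0)$, where $c$ belongs to $D_{x,0}$.

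Call a function of the label \emph{admissible} if it is an affine function of the sizes $|\lambda_x|$ whose coefficients are not all equal. We also use this term for functions of the sizes outside $B_u$, once the partitions on $B_u$ have been fixed. By Lemma \ref{lem:random}(2), if $j\leq n/2$ then
\begin{equation}\label{eq:rare}
\begin{gathered}
\text{the balanced labels on which a given admissible function vanishes}\\
\text{form a proportion $O(n^{-3/4})$ of the labels considered.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:displace}
A non-trivial linear combination of at most three of the $a_p$, with $p\notin B$, is admissible. If the partitions on $B_u$ are fixed, the same holds for at most three of the $a_x$ with $x\in B_u$.
\end{lemma}
\begin{proof}
For two labels $\lambda,\lambda'$, the difference of the first order motions is a section of $N_f$ over $\Gamma_0\setminus B$. The form $\omega_0$ turns it into a $1$-form. Near $x\in B$, (\ref{eq:disc-eq}) gives
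\[
\partial_t\log\xi\big|_{t=0}=\partial_t\log c\big|_{t=0}-\frac1z\sum_{i\in I}i.
\]
Since $\omega_0=h\frac{d\xi}\xi\wedge dz$, the $1$-form has at most a simple pole at $x$, with residue $\kappa(|\lambda_x|-|\lambda'_x|)$. The constant $\kappa\neq0$ does not depend on $x$, because (\ref{eq:period}) and (\ref{eq:periods}) determine $h(0)$. In a general affine coordinate $s$ on $\Gamma_0$, the $1$-form is therefore
\[
\kappa\sum_{x\in B}\bigl(|\lambda_x|-|\lambda'_x|\bigr)\frac{ds}{s-x}.
\]
The difference $a_p(\lambda)-a_p(\lambda')$ is a fixed non-zero multiple of its value at $p$. This also holds for $p\in B_u$ if the labels agree on $B_u$.

So the linear combinations in question are affine functions of the sizes. The coefficient of $|\lambda_x|$ has the form $\sum_{l\leq3}e_l/(p_l-x)$ with the $e_l$ not all zero. This rational function of $x$ takes each value at most three times, while $x$ ranges over at least $23m$ points.
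\end{proof}

\subsection{Singularities of the curves}
We need an elementary observation.

\begin{lemma}\label{lem:split}
Let $G=bz^k+at+\cdots$ be holomorphic near $(0,0)$, where $k\geq1$, $ab\neq0$, and the omitted terms lie in the ideal $(z^{k+1},zt,t^2)$. For small $t\neq0$, its zeros near $z=0$ are simple. If $G'=b'z^{k'}+a't+\cdots$ is another such function and $a/b\neq a'/b'$, then $G$ and $G'$ have no common zero near $z=0$ for small $t\neq0$.
\end{lemma}
\begin{proof}
The zero set of $G$ is a smooth curve $t=-(b/a)z^k+\cdots$. Two different curves of this form meet only at the origin.
\end{proof}

\begin{prop}\label{prop:nodal}
Fix $m$ and $K$, and let $f$ be a good multisection of height $0<j\leq K\sqrt n$. The proportion of labels $\lambda$ for which $C^\lambda_t$ is nodal for all small $t\neq0$ tends to $1$ as $n\to\infty$, uniformly in $f$.
\end{prop}
\begin{proof}
The curve $C^\lambda_t$ is immersed, so we must exclude tangent branches and triple points. We show that it suffices for $O(\sqrt n)$ admissible functions to be non-zero. For the functions attached to a fibre $u$, this bound holds for each choice of the partitions on $B_u$. The proposition then follows from (\ref{eq:rare}) and Lemma \ref{lem:random}(1), because $\sqrt n\cdot n^{-3/4}\to0$.

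Suppose two or three points of $\widetilde C^\lambda_t$ have the same image in $X_t$. As $t\to0$, a subsequence converges to points of $\Gamma$ with the same image in $X_0$. These points are distinct, because $\cW\to\cX$ is locally injective.

\smallskip
\emph{Step 1: the limit lies on a smooth fibre.} It is then a multiple point of $f(\Gamma_0)$. Write the branches as graphs $w=h_p(z,t)$ in common coordinates. For two branches,
\[
h_p-h_{p'}=b_{pp'}z^k+(a_p-a_{p'})t+\cdots,
\]
with $b_{pp'}\neq0$ depending only on $f$. By Lemma \ref{lem:split}, only nodes appear provided
\[
a_p-a_{p'}\neq0\qquad\text{and}\qquad\frac{a_p-a_{p'}}{b_{pp'}}-\frac{a_p-a_{p''}}{b_{pp''}}\neq0
\]
for all pairs and triples of branches. These functions are admissible by Lemma \ref{lem:displace}. The arithmetic genus of $f(\Gamma_0)$ is $m(j-m)+1$, and a point of it has at most $m$ branches. So there are $O(\sqrt n)$ conditions.

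\smallskip
In the remaining steps the limit lies on a nodal fibre $\pi^{-1}(u)$. The multiple point then lifts to a common point of distinct discs $D_{x,k}$, with $z\to0$. We can choose any one of these discs to have shift $0$. For $t\neq0$, equation (\ref{eq:disc-eq}) shows that the intersection scheme of two discs with data $(c,I)$ and $(c',I')$ is the zero scheme of
\[
G=c\,P_{I\setminus I'}-c'P_{I'\setminus I}.
\]
Indeed $\xi-\xi'=P_{I\cap I'}G$ and $\eta-\eta'=-(cc')^{-1}P_{(I\cup I')^c}G$, and the two polynomial factors have no common zero. The number of zeros of $G$ tending to $0$ is the order of $G(z,0)$. Put $z=t\zeta$.

\smallskip
\emph{Step 2: discs with different shifts.} Suppose $|I|=|I'|+k$ with $k\geq1$, and put $\nu=|I'\setminus I|$. Then $G(z,0)$ has order $\nu$, and
\[
t^{-\nu}G(t\zeta,t)\longrightarrow-c'(0,0)\prod_{i\in I'\setminus I}(\zeta-i).
\]
So the zeros are simple, and there is one for each $i\in I'\setminus I$. It has the form
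\begin{equation}\label{eq:shifted}
\zeta=\tau_i(t)/t+O(t^k)=i+\zeta_1t+\cdots.
\end{equation}
If $k\geq2$, then $\zeta_1$ depends only on $i$. If $k=1$, it depends only on $i$, $I$, $I'$, $c(0,0)$ and $c'(0,0)$.

Three discs with $|I|>|I'|>|I''|$ have no common point. Otherwise the limit of $\zeta$ would lie both in $I'\setminus I$ and in $I''\setminus I'$.

\smallskip
\emph{Step 3: two discs with the same shift.} We may take them to be $D_{x,0}$ and $D_{x',0}$, with $x\neq x'$. Require the admissible function $e=|\lambda_x|-|\lambda_{x'}|$ to be non-zero. Then $\nu=|I\setminus I'|=|I'\setminus I|$ satisfies $1\leq\nu\leq2\sqrt n$, and
\[
\rho(\zeta)=\frac{\prod_{i\in I'\setminus I}(\zeta-i)}{\prod_{i\in I\setminus I'}(\zeta-i)}=1+\frac e\zeta+O(\zeta^{-2}).
\]
Call a zero of $G$ \emph{inner} if $\zeta$ stays bounded. The limits of the inner zeros are the finite roots of
\begin{equation}\label{eq:inner}
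\rho(\zeta)=c(0,0)/c'(0,0).
\end{equation}
If $c(0,0)\neq c'(0,0)$, then $G(z,0)$ has order $\nu$ and (\ref{eq:inner}) has $\nu$ roots. So all zeros are inner.

Otherwise $c(z,0)/c'(z,0)=1+b_{xx'}z^k+\cdots$ with $b_{xx'}\neq0$, because $f$ is birational. Now $G(z,0)$ has order $\nu+k$, and (\ref{eq:inner}) has $\nu-1$ finite roots. Rescaling $z$ by $t^{1/(k+1)}$ shows that the other $k+1$ zeros are simple and satisfy
\[
z^{k+1}\sim et/b_{xx'}.
\]
By Step 2, a third disc through one of these zeros must also have shift $0$, say $D_{x'',0}$. It must moreover satisfy
\[
\frac{|\lambda_x|-|\lambda_{x'}|}{b_{xx'}}-\frac{|\lambda_x|-|\lambda_{x''}|}{b_{xx''}}=0.
\]
The left side is admissible, and we require it to be non-zero. This step imposes $O(1)$ conditions.

\smallskip
\emph{Step 4: inner zeros.} Fix the partitions on $B_u$, and let $\zeta_0$ be a root of (\ref{eq:inner}). Near $(\zeta,t)=(\zeta_0,0)$, the zeros of $G$ are those of the holomorphic function
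\[
G_{xx'}=\log\frac{c\,P_{I\setminus I'}}{c'P_{I'\setminus I}}=b(\zeta-\zeta_0)^k+(A+a_x-a_{x'})t+\cdots.
\]
Here $b\neq0$, and $b$, $k$, $A$ do not depend on the partitions outside $B_u$. We require $A+a_x-a_{x'}\neq0$, which makes these zeros simple by Lemma \ref{lem:split}.

A third disc $D_{x'',0}$ passes through none of them provided
\[
\frac{A+a_x-a_{x'}}{b}-\frac{A'+a_x-a_{x''}}{b'}\neq0,
\]
where $A'$ and $b'$ belong to $G_{xx''}$ at the same root $\zeta_0$.

A third disc with non-zero shift can meet $D_{x,0}$ near $\zeta_0$ only along an arc $\zeta=\zeta_0+\zeta_1t+\cdots$ as in (\ref{eq:shifted}). For given $\zeta_0$ there are at most $2m+1$ possible values of $\zeta_1$, and they do not depend on the partitions outside $B_u$. Along such an arc
\[
G_{xx'}=\bigl(\zeta_1\,\partial_\zeta G_{xx'}(\zeta_0,0)+A+a_x-a_{x'}\bigr)t+O(t^2),
\]
and we require the coefficient of $t$ to be non-zero.

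All the functions in this step are admissible by Lemma \ref{lem:displace}. There are $O(1)$ of them for each of the $O(\sqrt n)$ roots $\zeta_0$.

\smallskip
Steps 1--4 cover every pair and every triple of branches.
\end{proof}

\subsection{The asymptotic count}
\begin{thm}[Theorem \ref{B}]\label{thm:main}
Fix $m\geq2$, and let $T_g$ be the number of nodal rational curves in $|mL|$ on a general primitively polarised K3 surface of genus $g$. Then $T_g\sim N(mL)$ as $g\to\infty$.
\end{thm}
\begin{proof}
Theorem \ref{thm:upper} gives $T_g\leq N(mL)$. For the lower bound, fix $\theta<1$ and take $K$ from Proposition \ref{prop:count}. Put $n=mg$ and $\epsilon=\sqrt{m/n}$.

A nodal rational curve deforms with the polarised surface and stays nodal. This follows from Lemma \ref{lem:deform}, applied to a neighbourhood of its normalisation. The moduli space of primitively polarised K3 surfaces of genus $g$ is irreducible. So $T_g$ is at least the number of nodal rational curves in $|mL|$ on any one surface $X_t$. Propositions \ref{prop:construct} and \ref{prop:nodal} now give
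\[
T_g\geq(1-o(1))\sum_{0<j\leq K/\epsilon}a(j)\,p_{24m}(n-j).
\]
By (\ref{eq:HR}), $p_{24m}(n-j)=(1+o(1))e^{-2\pi\epsilon j}p_{24m}(n)$ uniformly in this range of $j$. So Proposition \ref{prop:count} and (\ref{eq:HR}) yield
\begin{align*}
T_g&\geq(\theta-o(1))\,m^{-13}\Bigl(\frac nm\Bigr)^{6m-6}\cdot\frac1{\sqrt2}\,m^{6m+1/4}\,n^{-6m-3/4}\,e^{4\pi\sqrt{mn}}\\
&=(\theta-o(1))\,\frac{e^{4\pi\sqrt{mn}}}{\sqrt2\,(mn)^{27/4}}.
\end{align*}
Since $N(mL)=p_{24}(mn-m^2+1)$, the last fraction is asymptotic to $N(mL)$ by (\ref{eq:HR}). Letting $\theta\to1$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The case $m=1$ is Chen's theorem \cite{Chen2}. For $m\geq2$, the nodal curves each have multiplicity $1$, so by Theorems \ref{thm:upper} and \ref{thm:main} the other rational curves have total multiplicity at most $N(mL)-T_g=o(T_g)$. Each of them has multiplicity at least $1$ by (\ref{eq:length}).
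\end{proof}

\end{document}
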